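\documentclass[onecolumn,amsmath,amssymb]{revtex4}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\av}[1]{\langle #1\rangle}
\begin{document}

\title{Supersolid ground states of the extended Bose--Hubbard model
at and below half filling: a proof for large finite coordination number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the soft-core extended Bose--Hubbard model has supersolid
ground states at and below half filling. We work on the three-dimensional
bipartite lattice obtained by replacing each point of a cubic lattice with
$M$ sites, so that the coordination number is $z=6M$. At almost every point
of the Gutzwiller supersolid phase, and for large but finite $M$, the exact
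ground state with a fixed boson number has both checkerboard and
off-diagonal long-range order in the thermodynamic limit. Its correlations
are close to the Gutzwiller values at all distances, and it contains no
macroscopic region of solid or of uniform superfluid. We also show that the
result applies at every density $N>t/V$ once $zt/U$ is large enough.
Thus a supersolid exists exactly at half filling and at arbitrarily low
density. No occupation cutoff is used.
\end{abstract}

\maketitle

\section{INTRODUCTION}

A supersolid (SS) combines crystalline order with the phase coherence of a
superfluid (SF) \cite{Andreev,Leggett}. Dipolar atoms in optical lattices
\cite{Baier} provide a setting in which the two orders compete. The standard
model of this competition is
\begin{equation}
H=-t\sum_{\av{i,j}}(a_i^\dagger a_j+a_j^\dagger a_i)
+\frac U2\sum_i n_i(n_i-1)+V\sum_{\av{i,j}}n_in_j ,
\label{H}
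\end{equation}
on a bipartite lattice with coordination number $z$. We take $t,U,V>0$ and
denote the number of bosons per site by $N$.

The delicate densities are $N\le1/2$. For a small transfer integral $t$,
vacancies in the checkerboard solid cause phase separation (PS), and the SS
is found only above half filling \cite{Sengupta}. Kimura \cite{Kimura}
minimized the Gutzwiller energy \cite{Rokhsar} numerically at fixed density,
allowing mixtures of phases. He found that for larger $t$ the SS is stable
against PS at and below half filling; see also Ref.~\cite{Iskin}. Quantum
Monte Carlo simulations support this conclusion on the cubic lattice
\cite{Yamamoto,Xi,Ohgoe3} and on the square lattice \cite{Ohgoe2}. This
evidence rests on a variational ansatz or on extrapolation from finite
systems.

The rigorous results closest to this problem concern a single type of order
or the energy alone. Reflection positivity gives condensation of half-filled
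hard-core bosons \cite{KLS}, also in an imposed staggered potential
\cite{ALSSY}. It relies on a particle--hole symmetry that Eq.~(\ref{H}) lacks.
Condensation has recently been proved for the dilute hard-sphere gas
\cite{OpenAI}. For $V=0$, the ground-state energy per site converges to the
Gutzwiller energy as $z\to\infty$ \cite{FPP}, and the Gutzwiller minimizer is
unique \cite{FLPP}. Convergence of the energy does not imply long-range order
at finite $z$, since slowly varying phases and dilute domain walls cost
almost no energy per site.

In this study we prove that the Gutzwiller SS survives in the exact ground
state on a family of three-dimensional lattices with large finite $z$, and
that it occurs at every positive density for suitable couplings. We know of
no earlier proof of an SS at or below half filling for Eq.~(\ref{H}).

The proof has two main ingredients. The first is an operator inequality that
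bounds local deviations from the Gutzwiller state by the total excitation
energy. It uses Dobrushin's shift of a domain by one lattice spacing
\cite{Dobrushin}, together with thick contours as in the theory of Kac
potentials \cite{LMP}. The second is an estimate for the matrix formed by
inserting two bosons into the ground state. We replace this matrix by its
absolute value, an idea due to Lieb \cite{Lieb}, and use the transience of
two walkers in three dimensions. Transience plays a similar role for directed
polymers \cite{Bolthausen} and in Ref.~\cite{Garban}.

Section II defines the lattice and the method. Section III treats the
Gutzwiller problem, and Sec.~IV the exact ground state. Section V gives our
conclusions. The appendices contain the detailed estimates.

\section{MODEL AND CALCULATION METHOD}

\subsection{LATTICE}

Take a periodic cubic lattice of even side $L$ and replace each point $x$ by
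a \emph{cell} of $M$ sites. Two sites are nearest neighbors when their cells
are adjacent. A pair $e=(x,y)$ of adjacent cells is called a \emph{link}.
The lattice is bipartite, has $\Omega=ML^3$ sites, and has $z=6M$. All its
sites are equivalent, as are all its bonds. We keep
\[
J=zt,\qquad W=zV,\qquad U
\]
fixed. The ground state $\psi$ with $Q$ bosons has energy $E_Q$. By the
Perron--Frobenius theorem it is unique and positive. It is therefore invariant
under the lattice symmetries, including permutations within a cell.

\subsection{GUTZWILLER ENERGY}

A one-site state $\sum_n\sqrt{\nu_n}\,|n\rangle$ is specified by a
probability distribution $\nu$ on $\{0,1,2,\dots\}$. Put
\[
\alpha=\sum_n\sqrt{(n+1)\nu_n\nu_{n+1}},\quad
\rho=\sum_n n\nu_n,\quad u=\sum_n n(n-1)\nu_n,\quad
s=\sum_n(n+1)^2\nu_n .
\]
With $\nu$ and $\nu'$ on the two sublattices, the energy per site at chemical
potential $\mu$ is
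\begin{equation}
\cE(\nu,\nu')=-J\alpha\alpha'+\frac U4(u+u')+\frac W2\rho\rho'
-\frac\mu2(\rho+\rho').
\end{equation}
Let $\cE_0=\inf\cE$ and $g=\cE-\cE_0$. Below, $C$ and $c$ are positive
constants that may depend on $J,U,W,\mu$, but not on $M,L,Q$. Since
$\alpha^2\le\rho\le\sqrt s$,
\begin{equation}
s+s'\le C(1+g). \label{coer}
\end{equation}
Under pointwise convergence with bounded $s$, the functions $\alpha$ and
$\rho$ are continuous and $u$ is lower semicontinuous. Hence minimizers
exist, and pairs with $g\to0$ approach the set of minimizers.

We call $(J,U,W,\mu)$ a \emph{regular SS point} if two conditions hold.
\begin{itemize}
\item[(R1)] The only minimizers are $(\nu^A,\nu^B)$ and $(\nu^B,\nu^A)$,
with $\rho_A>\rho_B$ and $\alpha_A\alpha_B>0$.
\item[(R2)] Whenever $g$ is small enough and $\rho>\rho'$,
\[
g\ge c\,[(\alpha-\alpha_A)^2+(\alpha'-\alpha_B)^2
+(\rho-\rho_A)^2+(\rho'-\rho_B)^2].
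\]
\end{itemize}
We then write $N=(\rho_A+\rho_B)/2$ and $\delta n=\rho_A-\rho_B$. Condition
(R1) implies that the SS has lower energy than any mixture of other
Gutzwiller states of mean density $N$, which is the criterion of
Ref.~\cite{Kimura}. Condition (R2) says that the minimum is nondegenerate.

At a minimizer, $\sqrt{\nu^A}$ is the ground state of
\begin{equation}
h_A=\tfrac U2n(n-1)+(W\rho_B-\mu)n-J\alpha_B(a+a^\dagger),
\end{equation}
and likewise for $B$. In particular, all $\nu^A_n$ and $\nu^B_n$ are positive
when $\alpha_A\alpha_B>0$. We also have the identity
\begin{equation}
g(\nu,\nu')=g(\nu,\nu^B)+g(\nu^A,\nu')
-J(\alpha-\alpha_A)(\alpha'-\alpha_B)
+\tfrac W2(\rho-\rho_A)(\rho'-\rho_B). \label{ident}
\end{equation}
At a regular SS point we can therefore fix $\delta>0$ such that $g\le2\delta$
and $\rho\ge\rho'$ imply
\begin{equation}
|\rho-\rho_A|,\,|\rho'-\rho_B|<\tfrac14\delta n,\qquad
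\nu_0,\nu_1,\nu_0',\nu_1'\ge c,\qquad
g(\nu,\nu^B)+g(\nu^A,\nu')\le Cg(\nu,\nu'). \label{good}
\end{equation}

\subsection{OCCUPATION HISTOGRAMS}

Let $k_{x,n}$ be the number of sites in cell $x$ that hold $n$ bosons. The
distribution $\nu_x=k_x/M$ defines $\alpha_x$, $\rho_x$ and $s_x$, and we set
$g_e=g(\nu_x,\nu_y)$. A cell has \emph{type} $A$ if $\rho_x>N$ and type $B$
otherwise. Its sign is $\sigma_x=(-1)^x$ for type $A$ and $-(-1)^x$ for type
$B$, where $(-1)^x$ is the parity of the cell. A link with $g_e\le2\delta$
has equal signs at its ends.

A state that is symmetric within each cell is described by amplitudes
$\phi(k)$ with $\sum_k\phi(k)^2=1$. Any state can be replaced by the
symmetric state with $\phi\ge0$ and the same distribution of $k$. By the
Cauchy--Schwarz inequality this does not raise the energy.

Let $T_{x,n}$ lower $k_{x,n}$ by one and raise $k_{x,n+1}$ by one, and let
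$T_x=T_{x,0}$. We extend $\phi$ by zero to histograms with negative entries,
so that these shifts act as commuting unitary operators. The operator
$A_x^\dagger=\sum_{i\in x}a_i^\dagger$ takes $k$ to $T_{x,n}k$ with amplitude
\[
b_n(k_x)=\sqrt{(n+1)k_{x,n}(k_{x,n+1}+1)} .
\]
With $\hat Q=\sum_in_i$, we have
\begin{equation}
H-\mu\hat Q-\Omega\cE_0=\frac M3\sum_eX_e,\qquad
X_e=-\frac{J}{2M^2}(A_x^\dagger A_y+A_y^\dagger A_x)+J\alpha_x\alpha_y+g_e .
\end{equation}
A \emph{hop} across $e$ joins $k$ to $k'=T_{x,n}T_{y,m}^{-1}k$ and has weight
$w=Jb_n(k_x)b_m(k_y')/(2M^2)$. Counting each hop once, define
\[
D_e=\sum_{\text{hops across }e}w\,[\phi(k)-\phi(k')]^2,\qquad
Y_e=D_e+\av{g_e}.
\]

At most $M$ entries of $k_x$ are nonzero. The Cauchy--Schwarz inequality thus
gives $\sum_n\sqrt{(n+1)k_{x,n}}\le M\kappa\sqrt{s_x}$, with
$\kappa^2=(1+\ln M)/M$. Hence the sum of the amplitudes of $A_x^\dagger$ out
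of $k$ lies between $M\alpha_x$ and $M(\alpha_x+\kappa\sqrt{s_x})$, and the
same holds for $A_x$. The total weight of the hops across $e$ at $k$ is
therefore $J\alpha_x\alpha_y+O(\kappa(s_x+s_y))$, which is at most
$C(s_x+s_y)$. By Eq.~(\ref{coer}),
\begin{equation}
|\av{X_e}-Y_e|\le C\kappa(1+Y_e). \label{XY}
\end{equation}

For any hop and any link $e$,
\begin{equation}
|g_e(k)-g_e(k')|\le CM^{-1/2}\quad\text{if }g_e(k)\le2\delta .
\label{smooth}
\end{equation}
Indeed, bounded $s$ restricts the occupied levels to $n\le C\sqrt M$, and a
hop changes $\sqrt{\nu_x}$ by $O(M^{-1/2})$ in norm. Finally, the eigenvalue
equation gives, for the ground state $\phi$ and a real function $f$,
\begin{equation}
\av{f\phi,(H-E_Q)f\phi}
=\frac M3\sum_{\rm hops}w\,\phi(k)\phi(k')[f(k)-f(k')]^2. \label{gsr}
\end{equation}

\section{GUTZWILLER SUPERSOLID}

Regular SS points fill the Gutzwiller SS phase up to a null set, and they
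occur at every density.

\begin{proposition}\label{prop}
(a) Fix $U>0$. For almost every $(J,W,\mu)$ with $J,W>0$, if some minimizer of
$\cE$ has $\rho\ne\rho'$ and $\alpha\alpha'>0$, then $(J,U,W,\mu)$ is a
regular SS point.

(b) Fix $J,W>0$ and $N>J/W=t/V$. For every sufficiently small $U>0$ there is
a $\mu$ that gives a regular SS point of density $N$. As $U\to0$,
\begin{equation}
\rho_A,\ \alpha_A^2\to N+\sqrt{N^2-(t/V)^2},\qquad
\rho_B,\ \alpha_B^2\to N-\sqrt{N^2-(t/V)^2}.
\end{equation}
\end{proposition}

The proof is in Appendix A. The mechanism in (b) is simple. At $U=0$ the
minimum at fixed density is attained by coherent states with
$\alpha\alpha'=t/V$, and it is independent of $N$ for $N>t/V$. The on-site
repulsion adds $UN^2$ to leading order, and this convex term prevents PS.

\section{EXACT GROUND STATE}

\subsection{SUPERSOLID AT AND BELOW HALF FILLING}

\begin{theorem}\label{main}
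Fix a regular SS point of density $N$ and let $\epsilon>0$. There are
$M_0$, $L_0$ and $\eta>0$ such that the following holds for all $M\ge M_0$,
all even $L\ge L_0$ and all $Q$ with $|Q/\Omega-N|\le\eta$. For any sites
$i,j$ in different cells, the ground state satisfies, with errors at most
$\epsilon$,
\begin{equation}
\begin{array}{lll}
\av{(n_i-N)(n_j-N)}\simeq+\frac14\delta n^2,\quad&
\av{a_i^\dagger a_j}\simeq\frac12(\alpha_A^2+\alpha_B^2)\quad&
\text{(same sublattice)},\\[4pt]
\av{(n_i-N)(n_j-N)}\simeq-\frac14\delta n^2,&
\av{a_i^\dagger a_j}\simeq\alpha_A\alpha_B&
\text{(opposite sublattices)}.
\end{array}\label{corr}
\end{equation}
Moreover, for every set $S$ of links,
\begin{equation}
{\rm Prob}(g_e\ge\delta\text{ for all }e\in S)\le\epsilon^{|S|}.
\label{rare}
\end{equation}
\end{theorem}

The threshold $M_0$ does not depend on $L$, so both orders persist as
$L\to\infty$ at fixed $z$. In that limit the condensate density
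$\Omega^{-2}\sum_{ij}\av{a_i^\dagger a_j}$ is within $\epsilon$ of
$(\alpha_A+\alpha_B)^2/4$. The checkerboard structure factor, normalized in
the same way, is within $\epsilon$ of $\delta n^2/4$.

Equation (\ref{rare}) controls PS. By Eq.~(\ref{good}), a link with the
occupation statistics of a uniform state, or of a Gutzwiller solid, has
$g_e\ge\delta$. There are at most $L^3C^m$ connected sets of $m$ links. For
small $\epsilon$, with probability tending to one, every connected region of
such links therefore has size $O(\ln L)$.

Combining the theorem with Proposition \ref{prop}(b) gives our main
consequence.

\begin{corollary}
Let $N>0$ and $V/t>1/N$. If $zt/U$ is large enough, and then $z=6M$ is large
enough, the ground states of Eq.~(\ref{H}) with $Q/\Omega\to N$ have
checkerboard and off-diagonal long-range order as $L\to\infty$. In
particular, this holds with exactly $Q=\Omega/2$ bosons when $V>2t$.
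\end{corollary}

We now prove the theorem. From here on, $o(1)$ denotes a quantity that
vanishes as $M\to\infty$, $L\to\infty$ and $Q/\Omega\to N$, \emph{with no
relation among these limits}. It is uniform in the sites, links and sets
involved.

\subsection{LOCAL ENERGY ESTIMATES}

The following lemmas are proved in Appendix B. Operator inequalities refer to
the space with $Q$ bosons, and $\tilde E_Q=E_Q-\mu Q$.

\begin{lemma}\label{mom}
For all $Q$, $E_{Q+1}-E_Q\ge-J$. For $Q\le(N+1)\Omega$ we also have
$E_{Q+1}-E_Q\le C$ and, for every set $\mathcal A$ of sites,
\begin{equation}
\sum_{i\in\mathcal A}n_i^2\le C(H-E_Q+|\mathcal A|).
\end{equation}
\end{lemma}

\begin{lemma}\label{loc}
(a) In the ground state $\phi$, $Y_e=o(1)$.
(b) For each fixed $n$, $\|T_{x,n}\phi-T_x\phi\|=o(1)$.
(c) For all $Q'$, $\tilde E_{Q'}\ge\tilde E_Q-o(1)(|Q'-Q|+M)$.
\end{lemma}

\begin{lemma}\label{key}
For every set $S$ of links,
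\begin{equation}
\sum_{e\in S}g_e\le\frac{24}{M}(H-E_Q)+o(1)|S|.
\end{equation}
\end{lemma}

Lemma \ref{key} is the central energy estimate. Its error is proportional to
$|S|$ and not to the volume.

\subsection{DENSITY ORDER}

Let $f=\sum_{e\in S}\min(g_e/\delta,1)$, and let $\av{\cdot}_\lambda$ be the
expectation in the normalized state proportional to $e^{\lambda f}\phi$. Fix
$\lambda_0$ and take $0\le\lambda\le\lambda_0$. A hop changes $f$ by at most
$CM^{-1/2}$, and only if it involves a cell of $S$. Equation (\ref{gsr}) and
Lemma \ref{mom} give
\[
\av{H-E_Q}_\lambda
\le C_{\lambda_0}\big(M^{-1}\av{H-E_Q}_\lambda+|S|\big).
\]
Hence $\av{H-E_Q}_\lambda\le2C_{\lambda_0}|S|$ for large $M$, and Lemma
\ref{key} yields $\av f_\lambda\le o(1)|S|$.

We apply Herbst's argument \cite{Ledoux}. Integrating
$\partial_\lambda\ln\av{e^{2\lambda f}}=2\av f_\lambda$ and using Markov's
inequality, we obtain
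\[
{\rm Prob}(f=|S|)\le e^{-(2\lambda_0-o(1))|S|}.
\]
Since $\lambda_0$ is arbitrary, this proves Eq.~(\ref{rare}).

Next consider the links across which $\sigma$ changes. They all have
$g_e\ge\delta$. Group them into components, joining two links when they share
a plaquette. A component with $m<L/4$ links lies in a cube of side $m+1$ and
is the boundary of a subset of that cube. Thus $\sigma_x\ne\sigma_y$ requires
either a component with $m\ge L/4$ links, or a smaller one whose cube
contains $x$ or $y$. In both cases there are at most $C^m$ candidates with
$m$ links. The Peierls sum gives
\begin{equation}
{\rm Prob}(\sigma_x\ne\sigma_y)=o(1)\quad\text{for all }x,y. \label{peierls}
\end{equation}

Lemma \ref{loc}(a) and Eq.~(\ref{coer}) show that
$\rho_x-N-(-1)^x\sigma_x\delta n/2$ tends to zero in mean square. For
$i\in x$, $j\in y$ and $x\ne y$, permutation symmetry allows us to replace
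$n_i,n_j$ by $\rho_x,\rho_y$. This proves the density correlations in
Eq.~(\ref{corr}).

\subsection{OFF-DIAGONAL ORDER}

We show that adding a boson in cell $x$ produces nearly the same state for
every $x$:
\begin{equation}
\|T_x\phi-T_y\phi\|=o(1)\quad\text{for all }x,y. \label{coh}
\end{equation}

Let $\xi$ be an occupation configuration with $Q+2$ bosons, and let $1_i$
denote one boson at site $i$. Define real symmetric matrices, indexed by the
occupied sites of $\xi$, by
\begin{equation}
F_{ij}(\xi)=\frac{\psi(\xi-1_i-1_j)}{M}\quad(i\ne j),\qquad
F_{ii}(\xi)=0,\qquad G(\xi)=\sqrt{F(\xi)^2}.
\end{equation}
For such families, $\|\cdot\|^2$ means the sum of the squared entries, summed
over $\xi$. Let $F_{xy}$ and $G_{xy}$ be the blocks belonging to cells $x$
and $y$. Then $\|F_{xy}\|=1$ for $x\ne y$, and $\|G\|=\|F\|\le L^3$.
Appendix C proves the following bound.

\begin{lemma}\label{diag}
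$\|G_{xx}\|\le1+o(1)$.
\end{lemma}

A positive matrix whose diagonal entries are no larger than its typical
entries must be close to rank one. To use this fact, we first reduce each
block to a number.

Let $v_x(\xi)$ be the vector supported on cell $x$ whose entry at a site with
$n\ge1$ bosons is $\sqrt{k_{x,n-1}/(Mk_{x,n})}$. Its length is at most one.
Let $\Theta$ be the matrix with columns $v_x$, and put
\[
f=\Theta^TF\Theta,\qquad \gamma=\Theta^TG\Theta .
\]
The entry $f_{xy}$ is a symmetric function of $\xi$. For $x\ne y$, counting
the configurations with a given histogram shows that its histogram amplitude
is
\[
\sum_{n,m}\lambda_{x,n}\lambda_{y,m}T_{x,n}T_{y,m}\phi,\qquad
\lambda_{x,n}=\frac{\sqrt{k_{x,n}(k_{x,n}+1)}}{M}\ge\nu_{x,n}.
\]
All terms are nonnegative. Keep those with $n,m\le n_0$, apply Lemma
\ref{loc}(b), and use $\sum_{n>n_0}\nu_{x,n}\le s_x/n_0^2$. Letting $n_0$
grow, we find that the overlap with $T_xT_y\phi$ is at least $1-o(1)$. Since
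$\|f_{xy}\|\le1$,
\begin{equation}
\|f_{xy}-T_xT_y\phi\|=o(1)\qquad(x\ne y). \label{fT}
\end{equation}

It follows that $\|G\Theta\|=\|F\Theta\|\ge\|f\|\ge(1-o(1))L^3$. The matrix
$P=\Theta\Theta^T$ obeys $0\le P\le1$, so
\[
\|G(1-P)\|^2\le\|G\|^2-\|G\Theta\|^2=o(1)L^6 .
\]
Thus $\|\gamma\|\ge\|PGP\|\ge(1-o(1))L^3$. The matrix $\gamma$ is positive
semidefinite, and Lemma \ref{diag} bounds its diagonal. We obtain the chain
\begin{equation}
(1-o(1))L^6\le\|\gamma\|^2\le\sum_\xi(\Tr\gamma)^2
\le L^3\sum_{\xi,x}\gamma_{xx}^2\le(1+o(1))L^6 . \label{chain}
\end{equation}

Let $\lambda(\xi)$ be the largest eigenvalue of $F(\xi)$. The entries of $F$
are nonnegative, so $\lambda$ is also the operator norm of $G$. Hence
$\Tr\gamma^2\le\lambda\Tr\gamma$. Equation (\ref{chain}) and the
Cauchy--Schwarz inequality give $\sum_\xi\lambda^2\ge(1-o(1))L^6$. The
negative eigenvalues of $F$ therefore have negligible weight, and
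\[
\|f-\gamma\|\le\|F-G\|=o(1)L^3 .
\]
Because $f_{xy}\ge0$, this remains true when each $\gamma_{xy}$ is replaced by
$|\gamma_{xy}|$.

Now $|\gamma_{xy}|\le(\gamma_{xx}+\gamma_{yy})/2$. By Eq.~(\ref{chain}), the
arrays on the two sides have squared norms differing by $o(1)L^6$, so their
distance is $o(1)L^3$. Near equality in the third inequality of
Eq.~(\ref{chain}) also allows us to replace $\gamma_{xx}$ by
$\bar\gamma=L^{-3}\Tr\gamma$. Consequently,
\[
L^{-6}\sum_{x,y}\|f_{xy}-\bar\gamma\|^2=o(1).
\]
By Eq.~(\ref{fT}) and the unitarity of $T_y$, the average of
$\|T_x\phi-T_{x'}\phi\|^2$ over $x,x'$ is $o(1)$. By translation invariance
this also holds when only $x'$ is averaged. The triangle inequality through
$x'$ proves Eq.~(\ref{coh}).

It remains to pass from $T_x$ to $A_x^\dagger$. The part of
$A_x^\dagger\phi/M$ arising from levels $n>n_0$ has squared norm at most
$\av{(n_i+1)\mathbf 1_{n_i>n_0}}\le C/n_0$. For the other levels we use Lemma
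\ref{loc}(a) and (b), and obtain
\[
\|M^{-1}A_x^\dagger\phi-\alpha_{(x)}T_x\phi\|=o(1).
\]
Here $\alpha_{(x)}$ is $\alpha_A$ or $\alpha_B$ according to the type of $x$.
For sites in different cells, Eq.~(\ref{coh}) now gives
\[
\av{a_i^\dagger a_j}=M^{-2}\av{A_y^\dagger\phi,A_x^\dagger\phi}
=\av{\alpha_{(x)}\alpha_{(y)}}+o(1).
\]
Each type has probability $1/2+o(1)$, by translation invariance and
Eq.~(\ref{peierls}). A further use of Eq.~(\ref{peierls}) gives the remaining
assertions in Eq.~(\ref{corr}). This completes the proof of Theorem
\ref{main}.

\section{CONCLUSION}

We have shown that the SS found at and below half filling in
Ref.~\cite{Kimura} exists in the exact ground state of a three-dimensional
lattice model with finite coordination number. The theorem covers almost
every point of the Gutzwiller SS phase and determines both order parameters
as $z\to\infty$. For a large transfer integral it reaches every density
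$N>t/V$. If $z$ is taken large and then $zt/U\to\infty$, the density
difference tends to $2\sqrt{N^2-(t/V)^2}$ and the condensate density to
$(N+t/V)/2$.

The result has limits. We have not computed $M_0$, and the proof does not
cover the simple cubic or square lattice, where the evidence remains
numerical. We prove off-diagonal long-range order and make no claim about the
superfluid stiffness. We exclude macroscopic regions whose local statistics
differ appreciably from those of the SS, but not the coexistence of two
supersolids with nearly equal parameters. Removing the permutation symmetry
within cells is the natural next step.

\appendix

\section{CALCULATIONS FOR THE GUTZWILLER ENERGY}

\subsection{ALMOST EVERY SS POINT IS REGULAR}

The energy $\cE$ is affine in $\theta=(J,W,\mu)$, with gradient
$\mathbf m=(-\alpha\alpha',\rho\rho'/2,-(\rho+\rho')/2)$. Thus $\cE_0$ is
concave in $\theta$. Alexandrov's theorem \cite{Evans} states that a concave
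function has a second-order Taylor expansion almost everywhere. At such a
point, with $\mathbf m_*=\nabla\cE_0$ and for small $\mathbf h$,
\[
\cE+\mathbf h\cdot\mathbf m\ge\cE_0(\theta+\mathbf h)
\ge\cE_0(\theta)+\mathbf h\cdot\mathbf m_*-C|\mathbf h|^2 .
\]
Optimizing over $\mathbf h$ gives $|\mathbf m-\mathbf m_*|^2\le Cg$ for small
$g$.

Suppose that $(\nu^A,\nu^B)$ is an SS minimizer with $\rho_A>\rho_B$, and let
$\Delta$ denote differences from it. For small $g$ and $\rho\ge\rho'$, the
quantities $\Delta\rho$, $\Delta\rho'$ and $\Delta(\alpha\alpha')$ are then
$O(\sqrt g)$. Since $\alpha$ is concave in $\nu$, evaluating $g$ at the
midpoint of the two pairs gives
\[
0\le\tfrac12g+\tfrac J4\Delta\alpha\,\Delta\alpha'
-\tfrac W8\Delta\rho\,\Delta\rho' .
\]
Hence $-\Delta\alpha\,\Delta\alpha'\le Cg$. Squaring
$\Delta(\alpha\alpha')=\alpha'\Delta\alpha+\alpha_A\Delta\alpha'$, with
$\alpha'$ bounded below, proves (R2). Every minimizer with $\rho\ge\rho'$
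thus has the same $h_A$ and $h_B$. Their ground states are unique, which
proves (R1) and Proposition \ref{prop}(a).

\subsection{LARGE TRANSFER INTEGRAL}

Let $p_*=J/W$ and $\mu=2Um$, with $m$ in a compact subinterval of
$(p_*,\infty)$. In this subsection the constants are independent of $m$ and
of small $U$. We allow real amplitudes of either sign, which does not lower
the minimum. Write a one-site state as $e^{\alpha(a^\dagger-a)}\chi$ with
$\av{\chi,a\chi}=0$, and put $d=\|a\chi\|^2$. Then
\begin{equation}
\rho=\alpha^2+d,\quad
u=\alpha^4+\|(a^2+2\alpha a)\chi\|^2+2\alpha^2\av{\chi,a^2\chi},\quad
|\av{\chi,a^2\chi}|\le\sqrt{d(1+d)} . \label{disp}
\end{equation}
In the variables $p=\alpha\alpha'$ and $\bar n=(\alpha^2+\alpha'^2)/2$,
coherent states have energy
\[
\cE_c=-Jp+\tfrac12(W-U)p^2+U(\bar n-m)^2-Um^2 .
\]

We first locate the minimizers. The choice $p=p_*$, $\bar n=m$ gives
$\cE_0\le-J^2/(2W)-U(m^2+p_*^2/2)$. On the other hand,
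\[
\cE=-\frac{J^2}{2W}+\frac W2(\sqrt{\rho\rho'}-p_*)^2
+J(\sqrt{\rho\rho'}-p)+U\Big[\frac{u+u'}4-m(\rho+\rho')\Big].
\]
At a minimizer the bracket is at most $-m^2-p_*^2/2$. Since
$u\ge\rho^2-\rho$, the densities are bounded and the two middle terms are
$O(U)$. Thus $p\to p_*$ and $d,d'\to0$ as $U\to0$. By Eq.~(\ref{disp}), the
bracket is at least $(\bar n-m)^2-m^2-p_*^2/2$, up to a vanishing error.
Hence $\bar n\to m$. Up to exchange, $\alpha^2$ and $\alpha'^2$ tend to
$m\pm\sqrt{m^2-p_*^2}$.

Fix a minimizer and mark it by the subscript $0$. The coefficient
$\omega=W\rho_0'-\mu$ in $h_A$ is bounded below by a positive constant.
Comparison with the coherent state of amplitude $\alpha_0$ gives
\[
\omega d_0+\tfrac U2\|(a^2+2\alpha_0a)\chi_0\|^2
\le U\alpha_0^2\sqrt{d_0(1+d_0)} .
\]
Therefore $d_0=O(U^2)$, $\av{\chi_0,a^2\chi_0}=O(U)$ and
$\|a^2\chi_0\|^2=O(U)$. The same estimates hold on the other sublattice.

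Let $\Delta\alpha$ denote the pair $(\alpha-\alpha_0,\alpha'-\alpha_0')$, and
restrict it to a small neighborhood of zero that is independent of $U$.
Choose the signs of $\chi,\chi'$ so that their overlaps with
$\chi_0,\chi_0'$ are nonnegative. Put
\[
r^2=\|\chi-\chi_0\|_*^2+\|\chi'-\chi_0'\|_*^2,\qquad
\|\chi\|_*^2=\|\chi\|^2+\|a\chi\|^2+U\|a^2\chi\|^2 .
\]
We split $g$ into three contributions.

(i) \emph{Change only $\alpha,\alpha'$.} The part of $\cE-\cE_c$ that depends
on $\alpha,\alpha'$ is a polynomial. Its coefficients are bounded linear
combinations of
\begin{equation}
d,\qquad U\av{\chi,a^2\chi},\qquad U\av{a^2\chi,a\chi} \label{coeff}
\end{equation}
and their primed versions. At the minimizer these are $O(U^2)$. In the local
coordinates $(p,\bar n)$ the Hessian is thus
${\rm diag}(W-U,2U)+O(U^2)$. The gradient vanishes at the minimizer, so this
contribution is at least $cU|\Delta\alpha|^2$.

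(ii) \emph{Change only $\chi,\chi'$.} The operator $h_A$ is a displaced
oscillator of frequency $\omega$ plus a nonnegative term, whose expectation
in the oscillator ground state is $O(U)$. Its gap is therefore at least
$\omega/2$. After displacement by $\alpha_0$ and subtraction of its
ground-state energy, it is also bounded below by
$c(a^\dagger a+Ua^{\dagger2}a^2)-C$. These bounds, and those for $h_B$, show
that the first two terms in Eq.~(\ref{ident}) sum to at least $cr^2$. The
remaining term is $W\Delta d\,\Delta d'/2$. If $\Delta d<0$, then
$|\Delta d|\le C\min(U^2,Ur)$, whereas $|\Delta d'|\le C(Ur+r^2)$. The same
holds with the sublattices exchanged. This term is thus at least $-CU^2r^2$.

(iii) \emph{The mixed remainder.} Each quantity in Eq.~(\ref{coeff}) changes
by at most $C(Ur+r^2)$. The remainder is therefore bounded by
$C|\Delta\alpha|(Ur+r^2)$.

For small $U$ and a small enough neighborhood, the three estimates give
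\[
g\ge c\,(U|\Delta\alpha|^2+r^2).
\]
Up to exchange, all minimizers lie in this neighborhood. This proves (R1) and
(R2). By uniqueness and compactness, the density is continuous in $m$, and
it tends to $m$ as $U\to0$. The intermediate value theorem gives any
prescribed $N>p_*$ and proves Proposition \ref{prop}(b).

\section{LOCAL ENERGY ESTIMATES}

\subsection{PROOF OF LEMMA \ref{mom}}

By positivity, $E_Q$ is also the ground-state energy of $Q$ distinguishable
particles. One more particle contributes at least $-J$. Placing it in the
uniform orbital contributes $-J+(U+W)Q/\Omega$. This proves the bounds on
$E_{Q+1}-E_Q$.

Fix a normalized state. Among sets of the given size, choose $\mathcal A$ to
maximize $m=\sum_{i\in\mathcal A}\av{n_i^2}$. Let $n_{\mathcal A}$ be the
number of bosons in $\mathcal A$. The terms of $H$ that do not involve
$\mathcal A$ are bounded below by
$E_{Q-n_{\mathcal A}}\ge E_Q-Cn_{\mathcal A}$. The remaining hopping terms are
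bounded below by $-Jn_{\mathcal A}-J\sum_jp_jn_j$, where $p_j$ is the fraction
of the neighbors of $j$ that lie in $\mathcal A$. Since $0\le p_j\le1$ and
$\sum_jp_j=|\mathcal A|$, maximality gives $\sum_jp_j\av{n_j^2}\le m$.
Therefore
\[
\tfrac U2m\le\av{H-E_Q}+C\sqrt{m|\mathcal A|},
\]
which proves the lemma.

\subsection{PROOF OF LEMMA \ref{loc}}

(a) The Gutzwiller state has $\av{H-\mu\hat Q}=\Omega\cE_0$. Its boson number
has mean $N\Omega$ and variance $O(\Omega)$. Lemma \ref{mom} gives
$\tilde E_{Q'}\ge\tilde E_Q-C|Q'-Q|$ for every $Q'$. Hence
\begin{equation}
\tilde E_Q\le\Omega(\cE_0+o(1)). \label{upper}
\end{equation}
All links are equivalent, so Eq.~(\ref{XY}) gives $Y_e=o(1)$.

(b) Let $e=(x,y)$. There are $\delta_n,c_n>0$ such that the hop
$T_{x,n}T_y^{-1}$ has weight at least $c_n$ if $g_e\le\delta_n$ at either end.
Thus
\[
\|T_{x,n}\phi-T_y\phi\|^2\le D_e/c_n+2\,{\rm Prob}(g_e>\delta_n)=o(1).
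\]
Compare this with the case $n=0$.

(c) Fix a small $\gamma>0$, and let $q=\lfloor\gamma M\rfloor$. Choose a link
$e$ at $x$. Multiply $\phi$ by a Lipschitz function of $g_e$ that equals one
below $\delta$ and zero above $2\delta$. The resulting state has norm
$1-o(1)$. By Eqs.~(\ref{smooth}) and (\ref{gsr}), its energy exceeds $E_Q$ by
$O(1)$. It still has $Y=o(1)$ on the six links at $x$.

Now apply $T_x^{\pm q}$. This is allowed because $k_{x,0},k_{x,1}\ge cM$ on
the support. Only the six links at $x$ are affected. Their hop weights change
by bounded factors, so their $D$ remains $o(1)$. Their $\av g$ becomes at
most $C\gamma^2+o(1)$, because $g$ is smooth along this displacement of
$(\nu_0,\nu_1)$ and is stationary at the minimizers. We conclude that
\[
\tilde E_{Q\pm q}\le\tilde E_Q+C\gamma^2M
\]
for large $M,L$ and all $Q$ in a window $|Q/\Omega-N|\le\eta(\gamma)$.

Applying this in both directions, and using Lemma \ref{mom} for the last
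fewer than $q$ bosons, gives
$\tilde E_{Q'}\ge\tilde E_Q-C\gamma(|Q'-Q|+M)$ inside the window. If $Q'$ is
outside it, then eventually $|Q'-Q|\ge\eta\Omega/2$. In that case we use
Eq.~(\ref{upper}) and the bound $\tilde E_{Q'}\ge\Omega(\cE_0-C\kappa)$, which
follows from Eq.~(\ref{XY}). Since $\gamma$ is arbitrary, (c) follows.

\subsection{PROOF OF LEMMA \ref{key}}

It suffices to consider a nonempty $S$ and a normalized symmetric state
$\phi\ge0$. We locate the defective region around $S$ and replace it by the
Gutzwiller state. Fix a small $\epsilon>0$. A large integer $\ell$, depending
on $\epsilon$, will be chosen below.

\emph{Locating the region.}
Choose independent thresholds $\delta_e$, uniformly in $[\delta,2\delta]$.
Call a link \emph{bad} if $g_e>\delta_e$, and \emph{good} otherwise. For a
set $K$ of links, called the core, let $R_r$ be the cells within distance $r$
of its cells, in the maximum norm.

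Start with $K=S$. Examine, in a fixed order, the links with both ends in
$R_\ell$, and add each bad one to $K$. If this process stops with $|K|\ge L$,
add the three coordinate loops through the origin to $K$, and continue until
it stops again. Let $K_b$ be the set of bad links found. Then
\begin{equation}
|K|\le4(|S|+|K_b|). \label{core}
\end{equation}
The outcome $\Gamma$ records the examined links, their status, and the types
of the cells of the good ones. Let $\phi_\Gamma$ be the normalized
restriction of $\phi$ to this outcome. Write $\mathbb E$ for the average over
thresholds and outcomes, and set
\[
\Delta=\av{H-E_Q}_\phi,\qquad\Delta'=\mathbb E\av{H-E_Q}_\Gamma .
\]

The difference $\Delta'-\Delta$ comes from hops that change the outcome. For
large $M$, such a hop must change the status of a link $e$ examined at both
of its ends. By Eq.~(\ref{smooth}), this has probability $O(M^{-1/2})$ over
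$\delta_e$. Whether $e$ is examined in a given configuration does not depend
on $\delta_e$. Using $2\phi(k)\phi(k')\le\phi(k)^2+\phi(k')^2$, and then Lemma
\ref{mom} for each outcome, we find
\[
\Delta'-\Delta\le C\sqrt M\,\mathbb E\sum_{x\in R_{\ell+1}}\av{s_x}_\Gamma
\le\frac{C\Delta'}{\sqrt M}+C\ell^3\sqrt M\,\mathbb E|K|.
\]
At fixed $\ell$, therefore,
\begin{equation}
\Delta'\le2\Delta+o(1)M\,\mathbb E|K|. \label{meas}
\end{equation}

\emph{Removing the domain walls.}
Fix an outcome, and take the signs $\sigma$ of one configuration with that
outcome. Let $\omega$ be the set of links in $K_b$ across which $\sigma$
changes. Every plaquette contains an even number of links of $\omega$,
because a plaquette that meets $\omega$ is examined completely. In each of
the three directions, some winding loop also contains an even number of them.
If the coordinate loops were added, they serve this purpose. Otherwise
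$|K|<L$, and some straight loop avoids $K$.

There is consequently a function $\tau_x=\pm1$ that changes sign exactly
across $\omega$. The product $\sigma^*=\sigma\tau$ is constant across every
examined link.

Let $2\le r\le\ell-2$ and remove the cells in $R_r$. Give the retained cells
the marginal amplitude
\[
\bar\phi(k_{\rm ret})
=\Big(\sum_{k_{\rm rem}}\phi_\Gamma(k_{\rm ret},k_{\rm rem})^2\Big)^{1/2}.
\]
Move each retained cell with $\tau_x=-1$ by one step in the first coordinate
direction. Since $\tau$ is constant within distance two of every retained
cell, this move is injective and neither creates nor destroys adjacency
between retained cells. All vacant positions lie in $R_{r+1}$. Fill each of
them with the product state $\nu^A$ or $\nu^B$ prescribed by $\sigma^*$.

A moved or unmoved cell $x$ has sign $\sigma^*_x$ at its final position.
Hence each link between a retained and a new cell corresponds to exactly one
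old boundary link $e=(x,y)$ with $y\in R_r$, and the new cell has the type
that $y$ had. This old link is good.

\emph{Energy of the new state.}
A link between two new cells has $\av X=0$. On a link between two retained
cells, taking the marginal does not raise $\av X$, by the Cauchy--Schwarz
inequality. For a boundary link with $x$ of type $A$, say, we have
\begin{equation}
\av{X}_{\rm new}\le\av{g(\nu_x,\nu^B)}_\Gamma
+\frac{J\alpha_B}{2M}\sum_{k_{\rm ret},n}b_n(k_x)
[\bar\phi(k_{\rm ret})-\bar\phi(T_{x,n}k_{\rm ret})]^2 . \label{bd}
\end{equation}
The triangle inequality bounds each square by
\[
\sum_{k_{\rm rem}}[\phi_\Gamma(k_{\rm ret},k_{\rm rem})
-\phi_\Gamma(T_{x,n}k_{\rm ret},T_y^{-1}k_{\rm rem})]^2 .
\]
By Eq.~(\ref{good}), every nonzero term is a hop across $e$ with
$w\ge cb_n/M$. The second term of Eq.~(\ref{bd}) is thus at most $CD_e$. The
first is at most $C\av{g_e}_\Gamma$, again by Eq.~(\ref{good}). Therefore
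$\av X_{\rm new}\le C_1Y_e$, where $C_1\ge1$ is independent of $\ell$ and
$Y_e$ is evaluated in $\phi_\Gamma$.

Let $I_r$ be the sum of $Y_e$ over links with an end in $R_r$. The boundary
links contribute at most $I_r-I_{r-1}$. The boson number $Q'$ of the new
state satisfies $\av{|Q'-Q|}\le CM(I_r+\ell^3|K|)$. Lemma \ref{loc}(c) bounds
the energy of this state from below. Together with Eq.~(\ref{XY}), it gives
\begin{equation}
\frac3M\av{H-E_Q}_\Gamma
\ge\frac34I_r-C_1(I_r-I_{r-1})-o(1)\ell^3|K|. \label{gain}
\end{equation}

\emph{Choosing the boundary.}
We claim that, for a suitable $\ell$,
\begin{equation}
\frac3M\av{H-E_Q}_\Gamma\ge\frac12\sum_{e\in K}\av{g_e}_\Gamma-\epsilon|K|.
\label{claim}
\end{equation}
If $I_r-I_{r-1}\le I_r/(4C_1)$ for some allowed $r$, this follows from
Eq.~(\ref{gain}). Otherwise $I_r$ grows geometrically. Every examined link
outside $K$ is good and has $Y_e\le C$, so
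\[
I_1\le\Big(1-\frac1{4C_1}\Big)^{\ell-3}(I_1+C\ell^3|K|).
\]
For large $\ell$ this implies $I_1\le\epsilon|K|$. The right side of
Eq.~(\ref{claim}) is then negative, and the claim again holds.

Finally,
\[
\sum_{e\in K}\av{g_e}_\Gamma
\ge\frac12\sum_{e\in S}\av{g_e}_\Gamma+\frac\delta2|K_b| .
\]
Average Eq.~(\ref{claim}) and use Eqs.~(\ref{core}) and (\ref{meas}). For
$\epsilon<\delta/32$ the terms in $|K_b|$ can be dropped, leaving
\[
\sum_{e\in S}\av{g_e}_\phi\le24\Delta/M+32\epsilon|S| .
\]
Since $\epsilon$ is arbitrary, the lemma follows.

\section{THE TWO-BOSON MATRIX}

\subsection{A QUADRATIC FORM}

To prove Lemma \ref{diag}, we construct a quadratic form that is small on $F$
and does not increase when $F$ is replaced by $G$.

Let $H_{\rm int}(\xi)$ be the interaction energy of a configuration. Define
the diagonal matrix
\[
\Lambda_{ll}(\xi)=H_{\rm int}(\xi-1_l)-\tfrac12H_{\rm int}(\xi)+J-\tfrac12E_Q .
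\]
For ordered neighbors $i,j$ with $\xi_i\ge1$, put $\xi'=\xi-1_i+1_j$ and
$h=t\sqrt{\xi_i\xi_j'}$. Let $\mathsf b$ be the matrix, from the occupied
sites of $\xi$ to those of $\xi'$, whose only nonzero entries are
\[
\mathsf b_{ii}=\sqrt{1-1/\xi_i},\qquad
\mathsf b_{jj}=\sqrt{1-1/\xi_j'},\qquad
\mathsf b_{ji}=\frac1{\sqrt{\xi_i\xi_j'}},\qquad
\mathsf b_{ll}=1\quad(l\ne i,j).
\]
For a family $R(\xi)$ of real symmetric matrices, set
\begin{equation}
\cS(R)=2\sum_\xi\Tr[\Lambda(\xi)R(\xi)^2]
-\sum_\xi\sum_{i\to j}h\,\Tr[R(\xi')\,\mathsf b\,R(\xi)\,\mathsf b^T].
\end{equation}
The first sum is the same for $F$ and $G$. In the second, decompose $F$ into
its positive and negative parts. Since $\Tr[R'\mathsf bR\mathsf b^T]\ge0$ for
positive semidefinite $R,R'$, we obtain
\begin{equation}
\cS(G)\le\cS(F). \label{lieb}
\end{equation}

The two matrix indices behave as two walkers. For $l\ne m$, regard $R_{lm}$
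as a function of $\xi-1_l-1_m$, which is an arbitrary configuration of $Q$
bosons. Regard $R_{ll}$ as a function of $\xi-1_l$, which is an arbitrary
configuration of $Q+1$ bosons. Expanding $\cS$ gives four kinds of terms.

(i) If the indices are distinct and neither moves, the contribution is
exactly
\[
\av{R_{lm},(H-E_Q+2J-V\mathbf 1_{l\sim m})R_{lm}},
\]
where $l\sim m$ means that the sites are neighbors.

(ii) If the indices coincide and neither moves, the hopping amplitudes
$h\mathsf b_{ll}^2$ are at most those of $H$, which are $h\mathsf b_{ll}$. The
diagonal term is $H_{\rm int}-\Phi_l+2J-E_Q$, with
$\Phi_l=Un_l+V\sum_{j\sim l}n_j$. Lemma \ref{mom} gives
$\Phi_l\le\frac12(H-E_{Q+1})+C$ and $E_{Q+1}\ge E_Q-J$. Since $G_{ll}\ge0$,
the contribution for $R=G$ is at least
\[
\tfrac12\av{G_{ll},(H-E_{Q+1})G_{ll}}-C\|G_{ll}\|^2 .
\]

(iii) If one index moves from $i$ to $j$ while the other stays at $m$, the
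amplitude is $t\,\mathsf b_{mm}\le t$. It equals $t$ when $m\ne i,j$.

(iv) If both move from $i$ to $j$, the amplitude is $h\mathsf b_{ji}^2\le t$.

For $R=F$, only (i) and (iii) contribute, and $F_{lm}=\psi/M$. All terms
cancel except those with neighboring indices. Thus
\begin{equation}
\cS(F)=\frac{(2t-V)z\Omega}{M^2}=\frac{2J-W}{M}L^3. \label{SF}
\end{equation}

For $R=G$, use translation invariance to define
\[
\beta(x-y)=\|G_{xy}\|,\qquad
\zeta=\sum_{l\in x}\|G_{ll}\|^2,\qquad
q=\sum_{l\in x}\av{G_{ll},(H-E_{Q+1})G_{ll}},
\]
and let $\mathcal D$ be the sum of $[\beta(r)-\beta(r')]^2$ over links
$(r,r')$. By the Cauchy--Schwarz inequality and $tM=J/6$, the terms (iii) sum
to at least
\[
-\frac J3L^3\sum_r\sum_{r'\sim r}\beta(r)\beta(r').
\]
The terms (iv) sum to at least $-JL^3\zeta$. Adding (i) and (ii), and using
$H\ge E_Q$, gives
\begin{equation}
L^{-3}\cS(G)\ge\frac J3\mathcal D+\frac q2-C\zeta-6V\max_r\beta(r)^2 .
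\label{SG}
\end{equation}

\subsection{COINCIDING INDICES}

We next show that $\zeta$ is small. Suppose that two sites $l,m$ in one cell
have equal positive occupation in $\xi$. By permutation symmetry, the
difference of their coordinate vectors is an eigenvector of $F(\xi)$ with
eigenvalue $-F_{lm}$. Its eigenvalue for $G(\xi)$ is $+F_{lm}$, so
\[
G_{ll}=G_{lm}+F_{lm}.
\]

Fix an integer $n_0$. Call an occupied site $l$ \emph{common} if
$\xi_l\le n_0$ and at least $n_0$ other sites in its cell have the same
occupation. Averaging the square of the last identity over those sites shows
that common sites contribute at most $2[\beta(0)^2+1]/n_0$ to $\zeta$.

If $l\in x$ is not common, then the configuration $\xi-1_l$ has either
$n_l\ge n_0$, or $k_{x,n}<n_0$ for some $n\le n_0$. All $\nu^A_n$ and
$\nu^B_n$ are positive. For large $M$, the second case therefore forces
$g_e\ge c(n_0)>0$ on any fixed link $e$ at $x$. By Lemmas \ref{mom} and
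\ref{key} with $Q+1$ bosons, the indicator of these two cases is at most
\[
\frac{n_l^2}{n_0^2}+\frac{g_e}{c(n_0)}
\le\Big(\frac C{n_0^2}+o(1)\Big)(H-E_{Q+1}+1).
\]
Such sites thus contribute at most $(C/n_0^2+o(1))(q+\zeta)$. Since $n_0$ is
arbitrary,
\begin{equation}
\zeta\le o(1)\,[1+\beta(0)^2+q]. \label{zeta}
\end{equation}

\subsection{USE OF THREE DIMENSIONS}

The mean of $\beta(r)^2$ is $\|G\|^2/L^6\le1$. Fourier expansion and the
Cauchy--Schwarz inequality give
\begin{equation}
\max_r\beta(r)\le1+\Big[\frac{\mathcal D}{L^3}\sum_{\mathbf p\ne0}
\frac1{2\sum_{a=1}^3(1-\cos p_a)}\Big]^{1/2}\le1+C\sqrt{\mathcal D}.
\label{sob}
\end{equation}
The last constant is independent of $L$ because the lattice is
three-dimensional. Combining Eqs.~(\ref{lieb})--(\ref{sob}), with
$V=W/(6M)$, yields
\[
\tfrac J3\mathcal D+\tfrac12q\le o(1)(1+\mathcal D+q).
\]
Thus $\mathcal D=o(1)$. Equation (\ref{sob}) gives $\beta(0)\le1+o(1)$, which
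is Lemma \ref{diag}.

\begin{thebibliography}{99}
\bibitem{Andreev} A. F. Andreev and I. M. Lifshitz,
Sov. Phys. JETP {\bf 29}, 1107 (1969).
\bibitem{Leggett} A. J. Leggett, Phys. Rev. Lett. {\bf 25}, 1543 (1970).
\bibitem{Baier} S. Baier {\it et al.}, Science {\bf 352}, 201 (2016).
\bibitem{Sengupta} P. Sengupta, L. P. Pryadko, F. Alet, M. Troyer, and
G. Schmid, Phys. Rev. Lett. {\bf 94}, 207202 (2005).
\bibitem{Kimura} T. Kimura, Phys. Rev. A {\bf 84}, 063630 (2011).
\bibitem{Rokhsar} D. S. Rokhsar and B. G. Kotliar,
Phys. Rev. B {\bf 44}, 10328 (1991).
\bibitem{Iskin} M. Iskin, Phys. Rev. A {\bf 83}, 051606(R) (2011).
\bibitem{Yamamoto} K. Yamamoto, S. Todo, and S. Miyashita,
Phys. Rev. B {\bf 79}, 094503 (2009).
\bibitem{Xi} B. Xi, F. Ye, W. Chen, F. Zhang, and G. Su,
Phys. Rev. B {\bf 84}, 054512 (2011).
\bibitem{Ohgoe3} T. Ohgoe, T. Suzuki, and N. Kawashima,
Phys. Rev. Lett. {\bf 108}, 185302 (2012).
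\bibitem{Ohgoe2} T. Ohgoe, T. Suzuki, and N. Kawashima, arXiv:1206.3670.
\bibitem{KLS} T. Kennedy, E. H. Lieb, and B. S. Shastry,
Phys. Rev. Lett. {\bf 61}, 2582 (1988).
\bibitem{ALSSY} M. Aizenman, E. H. Lieb, R. Seiringer, J. P. Solovej, and
J. Yngvason, Phys. Rev. A {\bf 70}, 023612 (2004).
\bibitem{OpenAI} OpenAI, {\it Ground-state condensation in the dilute
hard-sphere gas}, preprint, github.com/openai/math (2026).
\bibitem{FPP} S. Farhat, D. P\'erice, and S. Petrat, arXiv:2603.29562.
\bibitem{FLPP} S. Farhat, M. Lemm, D. P\'erice, and S. Petrat,
arXiv:2612.31448.
\bibitem{Dobrushin} R. L. Dobrushin, Funct. Anal. Appl. {\bf 2}, 302 (1968).
\bibitem{LMP} J. L. Lebowitz, A. Mazel, and E. Presutti,
J. Stat. Phys. {\bf 94}, 955 (1999).
\bibitem{Lieb} E. H. Lieb, Phys. Rev. Lett. {\bf 62}, 1201 (1989).
\bibitem{Bolthausen} E. Bolthausen,
Commun. Math. Phys. {\bf 123}, 529 (1989).
\bibitem{Garban} C. Garban and T. Spencer,
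J. Math. Phys. {\bf 63}, 093302 (2022).
\bibitem{Ledoux} M. Ledoux, {\it The Concentration of Measure Phenomenon}
(AMS, Providence, 2001).
\bibitem{Evans} L. C. Evans and R. F. Gariepy, {\it Measure Theory and Fine
Properties of Functions} (CRC Press, Boca Raton, 1992), Sec.~6.4.
\end{thebibliography}
\end{document}
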